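\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ts}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
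\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title[Topological obstructions to Griffiths positivity]{Topological obstructions to Griffiths positivity for ample vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound for the rank of a Griffiths-positive vector bundle on an abelian variety, and show that Picard bundles violate the analogous bound for ampleness. As an application, we construct an ample vector bundle on a polarized manifold whose Chern numbers are not those of any Griffiths-positive bundle on any polarized manifold. No deformation of this bundle, together with its base, is Griffiths-positive. We also find a smooth rank two bundle on a projective surface which has an ample holomorphic structure but no Griffiths-positive one.
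\end{abstract}

\maketitle

\section{Introduction}

A Griffiths-positive vector bundle on a compact complex manifold is ample, and Griffiths \cite{G} asked whether the converse holds. It does on curves \cite{U}. The question underlies the analytic approach to vanishing theorems, as in the work of Liu and Yang \cite{LY}, because a Bochner formula can be applied to an ample bundle only after a suitable metric has been found. Two well-known results pointed towards a positive answer.

\begin{theorem}[Fulton--Lazarsfeld \cite{FL}]\label{FL}
A weighted homogeneous polynomial of degree $n$ in $c_1,\dots,c_r$ is positive on all ample bundles of rank $r$ over projective $n$-folds if and only if it is positive on all Griffiths-positive ones. These polynomials are the nonzero nonnegative combinations of Schur polynomials.
\end{theorem}

\begin{theorem}[Berndtsson \cite{B}, Mourougane--Takayama \cite{MT}]
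If $E$ is ample, then $E\ts\det E$ is Griffiths-positive.
\end{theorem}

The answer has recently turned out to be negative.

\begin{theorem}[Du--Xie \cite{DX1}]
There is an ample bundle of rank two on an abelian surface which is not Griffiths-semipositive.
\end{theorem}

Other examples are given in \cite{O,LW}. The obstruction of Du and Xie holds on an analytically open subset of a moduli space, and their surface also carries a Griffiths-positive bundle with the same Chern classes \cite[Example~1.2]{DX2}. So a weaker form of the conjecture, suggested by Theorem \ref{FL}, remained possible. Can every ample bundle be deformed to a Griffiths-positive one? Does it at least have the topological type, or the Chern numbers, of a Griffiths-positive one?

We show that all these questions have negative answers, even when the base is allowed to change. By the Chern numbers of a triple $(X,L,E)$ we mean the integrals of all monomials in $c_i(X)$, $c_1(L)$ and $c_j(E)$.

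\begin{theorem}\label{main}
There exist a projective manifold $X$, an ample line bundle $L$ and an ample vector bundle $\sE$ on $X$ with the following property. Let $\sE'$ be a holomorphic vector bundle on a compact connected complex manifold $X'$, with $\dim X'=\dim X$ and $\rk\sE'=\rk\sE$. Assume one of the following conditions.
\begin{enumerate}
\item[(a)] Some graded ring isomorphism $H^*(X,\Z)\to H^*(X',\Z)$ takes $c_1(X)$, $c_1(\sE)$, $c_2(\sE)$ to $c_1(X')$, $c_1(\sE')$, $c_2(\sE')$.
\item[(b)] For some ample line bundle $L'$, the triples $(X,L,\sE)$ and $(X',L',\sE')$ have the same Chern numbers.
\end{enumerate}
Then $\sE'$ is not Griffiths-positive. If $\sE'$ is ample, it is not even Griffiths-semipositive.
\end{theorem}

Condition (a) holds for every pair that is deformation equivalent to $(X,\sE)$. Condition (b) holds for every conjugate of $(X,\sE)$ by an automorphism of $\C$. When the base is fixed, the phenomenon already occurs in the smallest possible dimension and rank.

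\begin{theorem}\label{surface}
There exist a smooth projective surface $Y$ and an ample bundle $\sE$ of rank two on $Y$, with $c_1^2=50$ and $c_2=37$, such that no ample rank two bundle on $Y$ with the same rational Chern classes is Griffiths-semipositive. In particular, no holomorphic structure on the smooth bundle underlying $\sE$ is Griffiths-positive.
\end{theorem}

Theorem \ref{main} needs an obstruction which does not depend on moduli. Liu and Yang call a bundle $(\eps_1,\eps_2)$-bounded by $L$ when its curvature lies between those of $L^{\eps_1}$ and $L^{\eps_2}$. We keep their lower bound and replace the upper bound by an algebraic condition.

\begin{definition}\label{control}
Let $L$ be an ample line bundle on an abelian variety $A$, and let $\omega_L$ be the translation-invariant form in $c_1(L)$. Let $\eps_1,\eps_2>0$. A vector bundle $E$ on $A$ is \emph{$(\eps_1,\eps_2)$-controlled by $L$} if
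\begin{enumerate}
\item $E$ has a smooth Hermitian metric $h$ with $\Theta^{E,h}\geq\eps_1\omega_L\ts Id_E$ in the sense of Griffiths;
\item there are an isogeny $\varphi:A'\to A$ and a line bundle $M$ on $A'$ with $c_1(M)=\eps_2\varphi^*c_1(L)$ and $\Hom(\varphi^*E,M)\neq0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{rank}
If $\dim A=g$ and $E$ is $(\eps_1,\eps_2)$-controlled by $L$, then
\begin{equation}\label{est}
\rk E\cdot\chi(L)\geq\left(\frac{\eps_1^2}{100\,\eps_2^3}\right)^{g}.
\end{equation}
\end{theorem}

On surfaces this gives an inequality for Chern numbers.

\begin{corollary}\label{chern}
Let $E$ be a bundle of rank $r$ on an abelian surface. Suppose that $L=\det E$ is ample, $E$ is slope semistable with respect to $L$, and $c_1(E)^2=2c_2(E)$. If $\Theta^{E,h}\geq\frac{\rho}{r}\,\omega_L\ts Id_E$ for some metric $h$ and some $\rho>0$, then
\[
c_1(E)^2\geq\frac{\rho^4\,r}{320000}.
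\]
\end{corollary}

Ampleness implies no such bound. The counterexamples are classical bundles.

\begin{theorem}\label{picard}
Let $C$ be any smooth projective curve of genus $g\geq2$, with Jacobian $(J,\theta)$. For $d\geq2g-1$, let $E_d$ be the dual of the Picard bundle of degree $d$.
\begin{enumerate}
\item The $\Q$-twist $E_d\la-t\theta\ra$ is ample if and only if $t<1/(gd)$.
\item If $\Theta^{E_d,h}\geq t\,\omega_\theta\ts Id$ for some metric $h$, then $t\leq10\,d^{1/(2g)}\lfloor d/g\rfloor^{-3/2}$.
\end{enumerate}
Hence, if $m=gd+1$ and $d$ is large in terms of $g$ only, the bundle $m_J^*E_d\ts\sO_J(-m\theta)$ is ample and not Griffiths-semipositive. Here $m_J$ is multiplication by $m$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The estimate (\ref{est}) is sharp up to the factor $100^g$ when $\eps_1=\eps_2$. Indeed, the dual of the Fourier--Mukai transform of $\sO_J(k\theta)$ has rank $k^g$ and is $(1/k,1/k)$-controlled by $\theta$.
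\item Theorem \ref{rank} is not a consequence of the integrality of $\chi(E)$, which is zero for Picard bundles. The proof shows that a connection Laplacian has a small eigenvalue for a definite proportion of all flat twists, and then counts eigenvalues. It is in the spirit of Putnam's inequality for hyponormal operators \cite{Pu}.
\item We have not optimized the constants. The bundle in Theorem \ref{main} has rank $10^{10}$, and its base has dimension about $4\cdot10^{20}$. We do not know whether Theorem \ref{main} holds with $X$ a surface.
\end{enumerate}
\end{remark}

\section{Background material}

We write $\equiv$ for numerical equivalence, and often use additive notation for line bundles. The bundle of lines in $E^*$ is $\pi:\P(E^*)\to X$. For a rational divisor class $\delta$, the twist $E\la\delta\ra$ is ample (resp. nef) if $\sO_{\P(E^*)}(1)+\pi^*\delta$ is. We refer to \cite[Chapter 6]{L} for these notions. Curvature is normalized by
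\[
\Theta^{E,h}=\frac{\sq}{2\pi}\sum R_{j\bar k}\,dz^j\wedge d\bar z^k,\qquad R_{j\bar k}=[\nabla_j,\nabla_{\bar k}].
\]

\begin{definition}
Let $\omega$ be a closed real $(1,1)$-form, written locally as $\frac{\sq}{2\pi}\partial\bar\partial\phi$. Let $h$ be a locally bounded measurable family of positive semidefinite Hermitian forms on a holomorphic bundle $F$. We call $h$ \emph{$\omega$-negative} if $e^{-\phi}|\sigma|_h^2$ is plurisubharmonic, as a distribution, for every local holomorphic section $\sigma$ of $F$.
\end{definition}

A smooth metric on $E^*$ is $\omega$-negative exactly when the dual metric satisfies $\Theta^E\geq\omega\ts Id_E$ in the sense of Griffiths; see \cite[Section 2]{R}. The condition is preserved by sums.

\begin{lemma}\label{average}
Let $f:Y\to A$ be a finite Galois covering of complex manifolds. If $f^*F$ has a smooth $f^*\omega$-negative metric, then $F$ has a continuous $\omega$-negative metric, which is smooth if $f$ is \'etale.
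\end{lemma}

\begin{proof}
The sum of the Galois translates descends to a continuous metric. It is smooth and $\omega$-negative off the branch divisor. A continuous function which is plurisubharmonic off a divisor is plurisubharmonic.
\end{proof}

The next result is the diamagnetic inequality. It requires no bound on the curvature.

\begin{theorem}[{\cite{HSU}}]\label{kato}
Let $\nabla$ be a unitary connection on a Hermitian bundle of rank $r$ over a compact Riemannian manifold. Then $\Tr e^{-\tau\nabla^*\nabla}\leq r\Tr e^{-\tau d^*d}$ for all $\tau>0$, where $d^*d$ acts on functions.
\end{theorem}

Let $S$ be a smooth projective surface with an ample line bundle $H$. Put $\deg G=c_1(G)\cdot H$ and $\mu(G)=\deg G/\rk G$. By the slopes of a torsion-free sheaf we mean those of its Harder--Narasimhan factors. Semistability is preserved by finite pullback and by tensor product. If $G$ is semistable, the Bogomolov inequality and the Hodge index theorem give
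\begin{equation}\label{bog}
\ch_2(G)\leq\frac{\rk G\cdot\mu(G)^2}{2H^2}.
\end{equation}
See \cite[Chapter 3]{HL} for these facts.

\begin{lemma}\label{curves}
Let $E,W$ be bundles on $S$ such that $\pi^*E\ts\sO(1)$ is ample on $\P(W^*)$. Let $\gamma:B\to S$ be a nonconstant map from a smooth projective curve, $M$ a quotient line bundle of $\gamma^*E$, and $Q\neq0$ a torsion-free quotient of $W$. Then
\[
\deg M+\frac{c_1(Q)\cdot\gamma_*B}{\rk Q}>0.
\]
\end{lemma}

\begin{proof}
On $\P(\gamma^*W^*)$, the line bundle $\pi^*M\ts\sO(1)$ is a quotient of an ample bundle. So $\gamma^*W\ts M$ is ample. The kernel $P$ of $W\to Q$ is locally free, and is a subbundle off a finite set. Thus $\gamma^*P$ injects into $\gamma^*W$. The quotient by its saturation has rank $\rk Q$ and degree at most $c_1(Q)\cdot\gamma_*B$, and its twist by $M$ is ample.
\end{proof}

We also need a vanishing lemma whose bound does not involve $K_S$. Its proof follows the method of Mumford and Reider (cf. \cite{Re}).

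\begin{lemma}\label{vanish}
For every $b>0$ there is $\lambda_0$ with the following property. Let $V$ be a bundle on a polarized surface $(S,H)$ with $c_1(V)\equiv0$. Suppose that $H^2$, $\rk V$, $c_2(V)$ and the absolute values of the slopes of $V$ are at most $b$. If $M\equiv\lambda H$ is a line bundle and $\lambda\geq\lambda_0$, then
\[
H^0(S,V\ts M^{-1})=H^1(S,V\ts M^{-1})=0.
\]
\end{lemma}

\begin{proof}
Put $D=\deg M=\lambda H^2$. The first group vanishes once $D>b$. Suppose that there is a nonsplit extension $0\to V\to U\to M\to0$. Let the Harder--Narasimhan factors $U_i$ of $U$ have ranks $r_i$ and slopes $\mu_1>\mu_2>\cdots\geq-b$. Then $\sum r_i\mu_i=D$, and by (\ref{bog})
\begin{equation}\label{sq}
\sum r_i\mu_i^2\geq2H^2\ch_2(U)\geq D^2-2b^2.
\end{equation}
Below, $O(1)$ is bounded in terms of $b$, and $D$ is large. Since $(\mu_1-\mu_i)(\mu_i+b)\geq0$, we have $\sum r_i\mu_i^2\leq\mu_1(D+O(1))$. Hence $\mu_1\geq D-O(1)$.

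Every subsheaf of $U$ has degree at most $D+O(1)$. So $U_1$ is a line bundle, and it maps nontrivially to $M$. This map is not an isomorphism, because the extension is nonsplit. Thus $\mu_1\leq D-1$. The other slopes are at least $-b$ and have weighted sum $D-\mu_1=O(1)$, so they are bounded. Therefore $\sum r_i\mu_i^2\leq(D-1)^2+O(1)$, contrary to (\ref{sq}).
\end{proof}

To recognize projective bundles, we use the cone and base-point-free theorems \cite{KM} and the following results.

\begin{theorem}\label{adj}
Let $X$ be a projective $n$-fold and $D$ an ample line bundle on $X$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.1]{W})} Let $R$ be a $K_X$-negative extremal ray, and let $l(R)$ be the minimum of $-K_X\cdot C$ over rational curves $C$ in $R$. If $F$ is a nontrivial fibre of the contraction of $R$, then
\[
\dim\operatorname{Locus}(R)+\dim F\geq n+l(R)-1.
\]
\item \textup{(\cite{KO})} If $-K_X\equiv(n+1)D$, then $(X,D)\cong(\P^n,\sO(1))$.
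\item \textup{(\cite[Lemma 2.12]{F})} Let $\pi:X\to S$ be an equidimensional morphism onto a normal variety. If the general fibre, polarized by $D$, is $(\P^k,\sO(1))$, then $S$ is smooth and $X$ is the projective bundle of the locally free sheaf $\pi_*D$.
\item \textup{(\cite[Chapter I, Theorem 3.2.1]{OSS})} A bundle on $\P^k$ which is trivial on every line is trivial.
\end{enumerate}
\end{theorem}

\section{A rank estimate for controlled vector bundles}

Let $E$ have rank $r$ and be $(\eps_1,\eps_2)$-controlled by $L$. Write $A=\C^g/\Lambda$ in coordinates for which $\omega_L=\frac{\sq}{2}\sum dz^j\wedge d\bar z^j$. The Euclidean volume of $A$ is then $\chi(L)$. Put
\[
F=E^*,\qquad a=\pi\eps_1,\qquad b=\pi\eps_2,
\]
and give $F$ the dual metric and its Chern connection $\nabla$. For $v\in\C^g$, consider the operators
\[
T_v=\sum v_j\nabla_{\bar j},\qquad T_v^*=-\sum\bar v_j\nabla_j,\qquad S_v=T_v+T_v^*
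\]
on smooth sections of $F$. Since $[T_v^*,T_v]=-\sum\bar v_jv_kR^F_{j\bar k}$, condition (1) of Definition \ref{control} gives the $L^2$ inequality
\begin{equation}\label{hypo}
\|T_v\psi\|^2-\|T_v^*\psi\|^2\geq a|v|^2\|\psi\|^2 .
\end{equation}
This still holds if $F$ is tensored with a flat unitary line bundle.

\begin{lemma}\label{family}
After tensoring $F$ with a flat unitary line bundle, there are nonzero smooth sections $\psi_q$ of $F$, holomorphic in $q\in\C^g$, such that
\begin{equation}\label{flow}
\frac{\partial\psi_q}{\partial q_j}=\nabla_{\bar j}\psi_q,\qquad\|\psi_q\|^2\leq Ce^{b|q|^2}.
\end{equation}
\end{lemma}

\begin{proof}
The line bundle $M$ in Definition \ref{control} has a metric of curvature $\eps_2\varphi^*\omega_L$. On $\C^g$ it has a holomorphic frame of squared norm $e^{-b|z|^2}$. A nonzero section of $\varphi^*F\ts M$ therefore gives a holomorphic section $\sigma\neq0$ of the pullback of $F$ to $\C^g$, with $|\sigma(z)|\leq Ce^{b|z|^2/2}$. For a unitary character $\alpha$ of $\Lambda$, form the Poincar\'e series
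\[
\psi_q(z)=\sum_{\lambda\in\Lambda}\alpha(\lambda)\,\sigma(z+\lambda)\exp\Big(-b\sum_j(z_j+\lambda_j)(\bar z_j+\bar\lambda_j+q_j)\Big).
\]
The term indexed by $\lambda$ has norm at most $C\exp(-\frac b2|z+\lambda+\bar q|^2+\frac b2|q|^2)$. This proves the bound in (\ref{flow}). By the Cauchy estimates for $\sigma$, the series converges locally uniformly with all derivatives. It defines a section of $F$ twisted by the flat bundle attached to $\alpha$. Both $\partial/\partial q_j$ and $\nabla_{\bar j}$ multiply the term indexed by $\lambda$ by $-b(z_j+\lambda_j)$, which proves the equation in (\ref{flow}).

Choose $z$ with $\sigma(z)\neq0$. As a function of $\alpha$, the vector $\psi_0(z)$ is an absolutely convergent Fourier series with nonzero constant term. So we can fix $\alpha$ with $\psi_0\neq0$. If $\psi_{q_0}=0$ for some $q_0$, then all $q$-derivatives vanish at $q_0$ by (\ref{flow}), and so $\psi_0=0$. Hence every $\psi_q$ is nonzero.
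\end{proof}

Let $e_j$ be the standard basis of $\C^g$. Then $S_{e_j}$ and $S_{\sq e_j}$ are $\sq$ times the covariant derivatives in the directions $\operatorname{Im}z_j$ and $\operatorname{Re}z_j$. List the vectors $e_j,\sq e_j$ as $v_1,\dots,v_{2g}$, and use them to identify the $q$-space with $\R^{2g}$. We can order the real coordinates $x_k$ of $z$ so that $S_{v_k}=\sq\,\nabla_{\partial/\partial x_k}$. For $\xi\in\R^{2g}$, let $\lambda_1(\xi)$ be the lowest eigenvalue of
\[
\Delta_\xi=\sum_{k=1}^{2g}(S_{v_k}-\xi_k)^2 .
\]
The function $\lambda_1$ is continuous, and is periodic under $\Lambda^*=\{\xi:\xi\cdot\Lambda\subset2\pi\Z\}$.

The following is the usual logarithmic convexity computation for a hyponormal operator. We will use both terms in the second derivative.

\begin{lemma}\label{convex}
The function $U(q)=\log\|\psi_q\|^2$ on $\R^{2g}$ satisfies
\[
\operatorname{Hess}U\geq a\,Id,\qquad\lambda_1(\grad U(q))\leq\Delta U(q),
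\]
where $\Delta U$ is the trace of $\operatorname{Hess}U$.
\end{lemma}

\begin{proof}
Let $\partial_v$ be the real directional derivative in $q$. By (\ref{flow}), $\partial_v\psi=T_v\psi$. Hence
\begin{align*}
\partial_v\|\psi\|^2&=\la S_v\psi,\psi\ra,\\
\partial_v^2\|\psi\|^2&=2\operatorname{Re}\la S_v\psi,T_v\psi\ra=\|S_v\psi\|^2+\|T_v\psi\|^2-\|T_v^*\psi\|^2.
\end{align*}
Therefore
\[
\partial_v^2U=\frac{\|(S_v-\partial_vU)\psi\|^2}{\|\psi\|^2}+\frac{\|T_v\psi\|^2-\|T_v^*\psi\|^2}{\|\psi\|^2}.
\]
By (\ref{hypo}), the second term is at least $a|v|^2$. The sum of the first terms for $v=v_1,\dots,v_{2g}$ is the Rayleigh quotient of $\psi_q$ for $\Delta_\xi$, with $\xi=\grad U(q)$. Both assertions follow.
\end{proof}

\begin{lemma}\label{count}
For $\tau>0$, the mean value of $e^{-\tau\lambda_1}$ over $\R^{2g}/\Lambda^*$ is at most $r\chi(L)(4\pi\tau)^{-g}$.
\end{lemma}

\begin{proof}
Decompose the sections of $F$ on $\C^g/k\Lambda$ under the covering group. The operator $\nabla^*\nabla$ becomes the direct sum of the $\Delta_\xi$ for $\xi\in k^{-1}\Lambda^*/\Lambda^*$. Theorem \ref{kato} and the formula for the heat kernel of a flat torus give
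\[
\sum_{\xi\in k^{-1}\Lambda^*/\Lambda^*}e^{-\tau\lambda_1(\xi)}\leq r\,k^{2g}\chi(L)(4\pi\tau)^{-g}\sum_{\lambda\in k\Lambda}e^{-|\lambda|^2/(4\tau)}.
\]
Divide by $k^{2g}$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Let $B_R$ be the ball of radius $R$ about $0$ in $\R^{2g}$, and let $R\to\infty$. By convexity $U\geq-O(R)$ on $B_R$, and by (\ref{flow}) $U\leq4bR^2+O(1)$ on $B_{2R}$. For $q\in B_R$ and $|v|=1$ it follows that
\[
\partial_vU(q)\leq\frac{U(q+Rv)-U(q)}{R}\leq R',\qquad R'=4bR+O(1).
\]
Thus $\grad U$ maps $B_R$ into $B_{R'}$. By the divergence theorem, the mean value of $\Delta U$ on $B_R$ is at most $2gR'/R=8gb+o(1)$.

By Lemma \ref{convex}, $\grad U$ is injective and has Jacobian at least $a^{2g}$. Jensen's inequality and a change of variables give
\begin{align*}
e^{-\tau(8gb+o(1))}|B_R|&\leq\int_{B_R}e^{-\tau\Delta U}dq\leq\int_{B_R}e^{-\tau\lambda_1(\grad U)}dq\\
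&\leq a^{-2g}\int_{B_{R'}}e^{-\tau\lambda_1(\xi)}d\xi .
\end{align*}
Divide by $|B_R|$, pass to the limit and apply Lemma \ref{count}. We obtain
\[
e^{-8gb\tau}\leq(4b/a)^{2g}\,r\chi(L)(4\pi\tau)^{-g}.
\]
For $\tau=1/(8b)$ this reads $r\chi(L)\geq\big(\eps_1^2/(32e\,\eps_2^3)\big)^g$. Finally, $32e<100$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chern}]
Let $s>2/r$ be rational. Choose an isogeny $\varphi$ and a line bundle $M\equiv s\varphi^*L$. Since $\ch_2(E)=0$,
\[
\chi(\varphi^*E^*\ts M)=\deg\varphi\cdot\Big(\frac{rs^2}{2}-s\Big)L^2>0.
\]
The group $H^2(\varphi^*E^*\ts M)$ is dual to $\Hom(M,\varphi^*E)$, which is zero by semistability. So $\Hom(\varphi^*E,M)\neq0$, and $E$ is $(\rho/r,s)$-controlled by $L$. Letting $s\to2/r$ in (\ref{est}) gives $rL^2/2\geq(\rho^2r/800)^2$.
\end{proof}

\section{Picard bundles}

Let $C$ be a curve of genus $g\geq2$ with base point $p_0$ and Abel--Jacobi map $\iota:C\to J$. Let $\sP$ be the Poincar\'e bundle on $C\times J$, normalized at $p_0$. For $d\geq2g-1$ put
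\[
F_d=\mathrm{pr}_{J*}\big(\sP(dp_0)\big),\qquad E_d=F_d^*.
\]
Then $\ch(E_d)=(d-g+1)+\theta$. Moreover, $\P(E_d^*)$ is the symmetric product $C^{(d)}$, and $\sO(1)$ is the class $x$ of $p_0+C^{(d-1)}$. See \cite[Chapter VII]{ACGH}. Part (1) of Theorem \ref{picard} is known (cf. \cite{Pa}); we include the short proof.

\begin{proof}[Proof of Theorem \ref{picard}]
(1) Let $\iota_i:C^d\to J$ be $\iota$ on the $i$-th factor. By the theorem of the cube,
\[
d\sum_i\iota_i^*\theta-\Big(\sum_i\iota_i\Big)^*\theta\equiv\sum_{i<j}(\iota_i-\iota_j)^*\theta .
\]
The left side is the pullback of $gd\,x-\pi^*\theta$. The right side is nef and has degree zero on the small diagonal. Hence $E_d\la-\theta/(gd)\ra$ is nef and not ample.

(2) Let $k=\lfloor d/g\rfloor$, and define $\delta:C\times J\to J$ by $\delta(p,y)=\iota(p)-y$. By Riemann's theorem and the seesaw principle, a suitable translate of the theta divisor pulls back under $\delta$ to the divisor of a section of $\sP(gp_0)\ts\mathrm{pr}_J^*M_0$, where $M_0\equiv\theta$. Take the $k$-th power of this section, and multiply it by the canonical section of $\sO_C((d-gk)p_0)$. Since $\sP^k=(1\times k_J)^*\sP$, the result is a nonzero section of $k_J^*F_d\ts M_0^k$. Here $M_0^k\equiv\frac1kk_J^*\theta$. So if $t>0$, the bundle $E_d$ is $(t,1/k)$-controlled by $\theta$. Theorem \ref{rank} gives $d\geq(t^2k^3/100)^g$, as required.

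The bound in (2) is $o(1/d)$ because $g\geq2$. The last assertion now follows from (1), (2) and Lemma \ref{average}, with $t=1/m$.
\end{proof}

In genus two, Picard bundles are determined by their Chern classes. This goes back to Mukai \cite{M1,M2}. We need a version in which only ampleness is assumed.

\begin{proposition}\label{classify}
Let $S$ be an abelian or bielliptic surface with an ample line bundle $\theta$ such that $\theta^2=2$. Let $E$ be an ample bundle of rank $r\geq2$ with $c_1(E)\equiv\theta$ and $\ch_2(E)=0$.
\begin{enumerate}
\item Every subsheaf of $E$ of rank less than $r$ has degree at most $0$. In particular, $E$ is stable.
\item If $S$ is abelian, then $(S,\theta)$ is the Jacobian of a smooth curve $C$. Up to translation, pullback by $-1$ and twisting by $\Pic^0(S)$, we have $E\cong E_d$ with $d=r+1$.
\item If $S$ is abelian, there is a map $\gamma:C\to S$ with $\gamma_*C\equiv d^2\theta$ such that $\gamma^*E$ has a quotient line bundle of degree $d$.
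\end{enumerate}
\end{proposition}

\begin{proof}
(1) A nonzero torsion-free quotient $Q$ of $E$ has big determinant. On $S$ all effective divisors are nef and the intersection form is even. So $c_1(Q)^2\geq2$, and the Hodge index theorem gives $\deg Q\geq2=\deg E$.

(2) A principally polarized abelian surface is a Jacobian or a polarized product $C_1\times C_2$ of elliptic curves. In the second case, $E|_{C_1\times\{y\}}$ is ample of degree one, hence stable. Its determinant does not depend on $y$, so by \cite{A} it is a fixed simple bundle $V$. Then $E\cong V\boxtimes M$ for a line bundle $M$. Its degree on $C_2$ is divisible by $r$, which is a contradiction. So $S$ is the Jacobian of a smooth curve $C$.

Every effective divisor in the class $\theta$ is a translate of $C$. Consequently, if a sheaf with $c_1\equiv\theta$ is locally the cokernel of an injective square matrix, it is a line bundle on a translate of $C$. We use this twice.

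We claim that $H^0(E\ts\beta)=0$ for general $\beta\in\Pic^0(S)$. If not, there are distinct $\alpha_1,\dots,\alpha_r\in\Pic^0(S)$ with nonzero maps $\alpha_i\to E$. Suppose that $k<r$ and that $G_k=\alpha_1\oplus\dots\oplus\alpha_k$ injects into $E$. By (1), $G_k$ agrees with its saturation in codimension one, hence everywhere. Since $\Hom(\alpha_{k+1},G_k)=0$, the sum $G_{k+1}$ also injects. Thus $E/G_r$ is a line bundle with $\chi=0$ on a translate of $C$. A general twist of it has no sections, and neither does a general twist of $G_r$. This proves the claim.

Let $\Phi$ be the Fourier--Mukai functor of $(S,\theta)$. We have $H^0(E^*\ts\beta)=0$ for all $\beta$ by ampleness. So $\Phi(E^*)$ is locally a complex of two vector bundles, in degrees $1$ and $2$. It is generically exact, by the claim, Serre duality and $\chi(E^*)=0$. Hence $\Phi(E^*)=\sG[-2]$, where $\sG$ is locally the cokernel of an injective square matrix. By \cite[Proposition 1.17]{M2}, $\ch(\sG)=(0,\theta,r)$. So $\sG$ is a line bundle of degree $r+1$ on a translate of $C$. The inversion theorem \cite[Theorem 2.2]{M1} gives $(-1)^*E^*\cong\Phi(\sG)$, which proves (2).

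(3) Restrict $\sO(1)$ to the small diagonal of $C^{(d)}$. This curve maps to $S$ by $d\cdot\iota$.
\end{proof}

Theorem \ref{picard} says nothing about the rank two bundle $E_3$. For it we use degeneration to an extension of two line bundles that are not pseudoeffective. This idea is due to Du and Xie \cite{DX1}; see also \cite{LW}.

\begin{lemma}\label{degenerate}
There is a smooth curve of genus two for which $F_3$ has no continuous $\frac17\omega_\theta$-negative metric.
\end{lemma}

\begin{proof}
Choose a family $A_s=\C^2/\Lambda_s$ of principally polarized abelian surfaces over a disc, with $A_0$ a product and $A_s$ a Jacobian for $s\neq0$. The theta divisors form a flat family of curves, whose central fibre is a union $C_1\cup C_2$ of two elliptic curves. After shrinking the disc, three sections through smooth points define a line bundle on this family with degrees $2$ and $1$ on $C_1$ and $C_2$. All its twists by $\Pic^0(A_s)$ have $h^0=2$ and $h^1=0$. So its relative Fourier--Mukai transform is a holomorphic family of rank two bundles $G_s$ on $A_s$. For $s\neq0$, $G_s$ is $F_3$ up to translation, sign and flat twist. Restriction to $C_2$ gives
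\[
0\to P\to G_0\to Q\to0,
\]
where, up to flat twists, the line bundles $P$ and $Q$ are pulled back from the two factors of $A_0$.

Suppose that $G_s$ has a continuous $\frac17\omega_\theta$-negative metric $h_s$ for every $s\neq0$. Trivialize the family on the product of $\C^2$ and the disc, so that $h_s$ becomes a matrix function on $\C^2$. Let $\phi_s$ be the positive Hermitian quadratic potential of $\frac17\omega_\theta$. Fix a closed ball $K$ containing a fundamental domain of $\Lambda_s$ for all small $s$, and normalize by $\max_K\operatorname{tr}h_s=1$.

The factors of automorphy are continuous in $s$, so the $h_s$ are locally uniformly bounded. Let $h_0$ be a weak limit along a sequence $s\to0$. It is a bounded, semidefinite, $\frac17\omega_\theta$-negative form on $G_0$. It is nonzero, by the mean value inequality for the plurisubharmonic functions $e^{-\phi_s}\operatorname{tr}h_s$.

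Choose product coordinates with $P$ flat in the $z_2$-direction. On $\C^2$, $P$ has a holomorphic frame $\sigma$ whose norm, for a smooth metric on $A_0$, depends only on $z_1$. The nonnegative plurisubharmonic function $e^{-\phi_0}|\sigma|^2_{h_0}$ then tends to zero as $z_2\to\infty$, so it vanishes. Thus $h_0$ comes from a $\frac17\omega_\theta$-negative form on $Q$. The same argument in the $z_1$-direction gives $h_0=0$, a contradiction.
\end{proof}

\section{Examples}

It remains to turn the fractional twist $E_d\la-\theta/m\ra$ into a vector bundle while keeping the rigidity of Proposition \ref{classify}. We do this first on a projective bundle, and then on a ramified covering.

\begin{example}\label{ex1}
Let $(J,\theta)$ be the Jacobian of any smooth curve of genus two, and put
\[
r=10^{10},\qquad d=r+1,\qquad m=2d+1,\qquad N=m^2,\qquad n=N+1.
\]
Note that $r$ and $N$ are coprime. Let $W$ be the Fourier--Mukai transform of $\sO_J(m\theta)$. By \cite[Proposition 3.11]{M1}, $m_J^*W\cong\sO_J(-m\theta)^{\oplus N}$. So $\ch(W)=(N,-m\theta,1)$. Let $X=\P(W^*)$, which has dimension $n$. Write $\xi=\sO_X(1)$, and write $\theta$ also for $\pi^*\theta$. Put
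\[
\sE=\pi^*E_d\ts\xi,\qquad L=\theta-2mK_X .
\]
Then
\begin{equation}\label{classes}
K_X\equiv-N\xi-m\theta,\qquad c_1(\sE)\equiv r\xi+\theta .
\end{equation}
Base change by $m_J$ gives an \'etale covering $J\times\P^{N-1}\to X$. On it, $-K_X$ becomes $\sO_{\P^{N-1}}(N)$, and $\sE$ becomes $(m_J^*E_d\ts\sO_J(-m\theta))\boxtimes\sO(1)$. Hence $L$ is ample. Since $m>2d$, $\sE$ is ample by Theorem \ref{picard}.
\end{example}

\begin{proposition}\label{recognize}
Let $(X,L,\sE)$ be as in Example \ref{ex1}. Suppose that $(X',\sE')$ satisfies the hypotheses of Theorem \ref{main} and that $\sE'$ is ample. Then there are a surface $S$, an ample line bundle $\theta$ on $S$ with $\theta^2=2$, and bundles $E',W'$ on $S$ such that
\begin{gather*}
X'=\P(W'^*),\qquad\sE'=\pi^*E'\ts\sO(1),\\
\ch(E')\equiv(r,\theta,0),\qquad\ch(W')\equiv(N,-m\theta,1).
\end{gather*}
In case \textup{(a)}, $S$ is abelian. In case \textup{(b)}, $S$ is abelian or bielliptic, and $W'$ is semistable.
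\end{proposition}

\begin{proof}
The manifold $X'$ is projective, since $\det\sE'$ is ample. Write $K=K_{X'}$.

\emph{Step 1.} We find line bundles $\xi,\theta$ on $X'$ such that (\ref{classes}) holds for $(X',\sE')$, and all intersection numbers of $\xi$, $\theta$, $c_2(\sE')$ are the same as on $X$.

In case (a), take the images of $\xi$ and $\theta$. They are integral classes, and they are rational combinations of $K$ and $c_1(\sE')$ because $N\neq rm$. So they come from line bundles. The isomorphism preserves the orientation, since $c_1(\sE)^n$ and $c_1(\sE')^n$ are both positive.

In case (b), choose integers $u,v$ with $ur+vN=1$. Define
\[
\theta=L'+2mK,\qquad\xi=u(\det\sE'-\theta)-v(K+m\theta).
\]
The same formulas hold numerically on $X$, so the intersection numbers agree. If $Z$ is $K+N\xi+m\theta$ or $c_1(\sE')-r\xi-\theta$, then $Z\cdot L'^{\,n-1}=Z^2\cdot L'^{\,n-2}=0$. So $Z\equiv0$ by the Hodge index theorem.

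\emph{Step 2.} We show that $\theta$ is nef. The ample class $H=c_1(\sE')/r$ has degree at least $1$ on every rational curve, because $\sE'$ is ample of rank $r$. We have
\[
K+NH\equiv(N/r-m)\,\theta,\qquad N/r-m>0.
\]
For $\tau>N$ we have $(K+\tau H)^n>0$, since the corresponding class on $X$ is ample. Suppose that $\theta$ is not nef. By the cone theorem, there is $\tau>N$ such that $K+\tau H$ is nef and vanishes on an extremal ray $R$. Then $l(R)\geq\tau>n-1$. By Theorem \ref{adj}(1), the curves in $R$ cover $X'$. So $(K+\tau H)^n=0$, a contradiction.

\emph{Step 3.} The line bundle $D=\xi+\theta\equiv H+(1-1/r)\theta$ is ample, and so is $N\theta-K\equiv ND+m\theta$. By the base-point-free theorem, there is a morphism $\pi:X'\to S$ with connected fibres onto a normal projective variety, such that $\theta$ is the pullback of an ample line bundle. We denote this line bundle by $\theta$ too. The intersection numbers show that $\dim S=2$. On a general fibre $-K\equiv ND$, so this fibre is $(\P^{N-1},\sO(1))$ by Theorem \ref{adj}(2).

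Suppose that $\pi$ contracts a prime divisor $Z$ to a point. The limits $\ell$ of lines in general fibres cover $X'$ and satisfy $Z\cdot\ell=0$. They are irreducible, since $D\cdot\ell=1$. Choose such a curve $\ell$ meeting $Z$; then $\ell\subset Z$.

Let $T$ be a general complete intersection surface. The Hodge index theorem on $T$ gives $Z\cdot(Z\cap T)<0$. The face $\{\theta=0\}$ of the cone of curves is $K$-negative, so it contains an extremal ray $R$ with $Z\cdot R<0$. Its locus lies in $Z$, and $l(R)\geq N=n-1$. By Theorem \ref{adj}(1), $Z$ is a single fibre of the contraction of $R$. Then $Z\cdot\ell<0$, a contradiction.

So $\pi$ is equidimensional. By Theorem \ref{adj}(3), $S$ is smooth and $X'=\P(W'^*)$, with $W'=\pi_*\xi$ and $\xi=\sO(1)$. On a line in a fibre, $\sE'$ is ample of rank and degree $r$, so it is $\sO(1)^{\oplus r}$. By Theorem \ref{adj}(4), $\sE'=\pi^*E'\ts\xi$ for a bundle $E'$ on $S$. On $S$ we have $\theta^2=2$, because $\theta^2\xi^{N-1}=2$ on $X'$.

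\emph{Step 4.} In case (a), $S$ has the Betti numbers of $J$. The product of a basis of $H^1(X',\Z)=H^1(S,\Z)$ is a nonzero indivisible class, as it is on $X$. So the Albanese map of $S$ has degree one. It is an isomorphism, since $b_2(S)=6$.

In case (b), Riemann--Roch gives $\chi(S,k\theta)=\chi(X',k\theta)=k^2$. So $K_S\cdot\theta=0$ and $\chi(\sO_S)=0$. Also $Nc_2(S)=c_n(X')=0$. Noether's formula gives $K_S^2=0$, and hence $K_S\equiv0$. Thus $S$ is abelian or bielliptic.

In both cases (\ref{classes}) now gives $c_1(W')\equiv-m\theta$ and $c_1(E')\equiv\theta$. The numbers $\xi^n$ and $c_2(\sE')\xi^{n-2}$ then determine $\ch_2(W')$ and $\ch_2(E')$, which must equal their values on $J$.

Finally, in case (b) we have $L'\equiv2mN\big(\xi+(\frac1m+\frac1{2mN})\theta\big)$. So $W'\la(\frac1m+\frac1{2mN})\theta\ra$ is ample. For a nonzero torsion-free quotient $Q$ of $W'$, this gives
\[
m\deg Q+2\rk Q>-\frac{\rk Q}{N}\geq-1 .
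\]
The left side is an integer. Hence $\mu(Q)\geq-2/m=\mu(W')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(X,L,\sE)$ from Example \ref{ex1}. A Griffiths-positive bundle is ample. So it suffices to reach a contradiction when $\sE'$ is ample and Griffiths-semipositive. We use the notation of Proposition \ref{recognize}.

By Lemma \ref{curves} with $Q=W'$, the twist $E'\la-\theta/m\ra$ is nef. So $E'$ is ample, and Proposition \ref{classify} applies to it.

\emph{Step 1.} We show that $W'$ has a torsion-free quotient $Q$ with all slopes at most $-2/m$ and
\begin{equation}\label{Q}
\ch_2(Q)\geq1,\qquad\deg Q\geq-2m-1 .
\end{equation}
In case (b) take $Q=W'$. In case (a), let $P\subset W'$ be the part of the Harder--Narasimhan filtration with positive slopes. If $\deg P\geq2$, then
\[
\mu(W'/P)\leq-\frac{2m+2}{m^2-1}=-\frac1d .
\]
But Lemma \ref{curves} and Proposition \ref{classify}(3) give $d+d^2\mu(W'/P)>0$. Hence $\deg P\leq1$.

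Let $G$ be a Harder--Narasimhan factor of $W'$ with $\mu(G)>-2/m$. By (\ref{bog}), $\ch_2(G)\leq1/4$ if $\mu(G)>0$, and $\ch_2(G)<N/m^2=1$ otherwise. On an abelian surface $\ch_2(G)=\chi(G)$ is an integer, so $\ch_2(G)\leq0$. These factors have total degree at most $1$. The quotient of $W'$ by the corresponding step of the filtration therefore satisfies (\ref{Q}).

\emph{Step 2.} There is an \'etale covering $\nu:A\to S$ of degree at most $6$ by an abelian surface. Let $\varphi:A\to A$ be multiplication by $3m$, and put $f=\nu\circ\varphi$ and $t=1/(3m)$. The line bundle $M=3m\,\nu^*\theta$ satisfies $M\equiv tf^*\theta$. By (\ref{Q}),
\[
\frac{\chi(f^*Q\ts M)}{\deg f}=\ch_2(Q)+t\deg Q+t^2\rk Q>0 .
\]
All slopes of $f^*Q\ts M$ are negative, since $2t<2/m$. So this sheaf has no sections, and its $H^2$ is nonzero. By Serre duality there is a nonzero map
\[
u:f^*W'\to M^{-1}.
\]
We add to $M$ the divisor along which $u$ vanishes. Then $u$ is surjective outside a finite set $\Sigma$. Effective divisors on $A$ are nef, so $M$ still has a metric of curvature at least $t\omega$, where $\omega=\omega_{f^*\theta}$.

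\emph{Step 3.} The map $u$ defines a lifting $A\setminus\Sigma\to X'$ of $f$, under which $\sE'$ pulls back to $f^*E'\ts M^{-1}$. So $f^*E'^*$ has a smooth $t\omega$-negative metric $h$ on $A\setminus\Sigma$. Explicitly, for a local frame $e$ of $M$,
\[
|\sigma|_h^2=\frac{|\sigma\ts u^*(e)|^2_{\sE'^*}}{|e|^2}.
\]
This tends to zero at $\Sigma$. Thus $h$ extends to a continuous $t\omega$-negative form on $A$.

Near a point of $\Sigma$, choose a holomorphic frame and a potential $\phi$ of $t\omega$. Convolve the matrix $e^{-\phi}h$ with a mollifier. The result is smooth and positive definite, and it is $0$-negative because it is an average of translates. It converges to $e^{-\phi}h$ in $C^2$ on a spherical shell around the point. Gluing with a fixed cutoff function on this shell, we obtain a smooth $t'\omega$-negative metric on $f^*E'^*$ for any $t'<t$.

By Lemma \ref{average} applied to $\varphi$, the bundle $\nu^*E'$ has a metric with curvature at least $t'\omega_{\nu^*\theta}\ts Id$. It is semistable, and $2c_2(\nu^*E')=c_1(\nu^*E')^2\leq12$. Since $t=1/(6r+9)$, we may take $t'=1/(7r)$. Corollary \ref{chern} with $\rho=1/7$ gives
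\[
r\leq12\cdot320000\cdot7^4=9219840000<10^{10}.
\]
This is the desired contradiction.
\end{proof}

The second example uses a Bloch--Gieseker covering \cite{BG}, whose degree is fixed while its branch divisor grows.

\begin{example}\label{ex2}
Let $(J,\theta)$ be the Jacobian of a curve as in Lemma \ref{degenerate}. Let $k$ be a large integer congruent to $1$ modulo $7$. Three general sections of $\sO_J(k\theta)$ define a finite map $J\to\P^2$. Let $f:Y\to J$ be the pullback of the covering
\[
[y_0:y_1:y_2]\mapsto[y_0^7:y_1^7:y_2^7].
\]
The branch divisor has simple normal crossings, so $Y$ is smooth. The fibre over a crossing is a single point, so $Y$ is connected.

Fix a primitive seventh root of unity $\zeta$, and let $\gamma_i$ multiply $y_i$ by $\zeta$. The Galois group $\Gamma\cong(\Z/7)^2$ is generated by $\gamma_0,\gamma_1,\gamma_2$, with $\gamma_0\gamma_1\gamma_2=1$. The element $\gamma_i$ fixes the curve $R_i=\{y_i=0\}$ pointwise. The stabilizer of a point $y$ is generated by those $\gamma_i$ for which $y\in R_i$.

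Put $H=f^*\theta$, and let $M=\sO_Y(R_i)$ be the pullback of $\sO_{\P^2}(1)$. Then $H^2=98$ and $M\equiv\frac k7H$. The line bundle $B=M-\frac{k-1}{7}H$ satisfies $7B=H$. By Theorem \ref{picard}(1),
\[
\sE=f^*E_3\ts B^{-1}
\]
is ample, because $1/7<1/6$. It has $c_1(\sE)\equiv\frac57H$, $c_1(\sE)^2=50$ and $c_2(\sE)=37$.
\end{example}

\begin{proof}[Proof of Theorem \ref{surface}]
Let $\sE'$ be an ample rank two bundle on the surface $Y$ of Example \ref{ex2}, with the rational Chern classes of $\sE$. Its slopes with respect to $H$ lie between $0$ and $c_1(\sE')\cdot H=70$. For $\gamma\in\Gamma$, the bundle $V_\gamma=\sE'^*\ts\gamma^*\sE'$ therefore has slopes in $[-70,70]$. It also has $c_1\equiv0$ and $c_2=98$. None of these numbers depends on $k$ or on $\sE'$. By Lemma \ref{vanish} we can fix $k$ so that, for every such $\sE'$, the restriction maps
\[
H^0(Y,V_\gamma)\to H^0(R_i,V_\gamma|_{R_i})
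\]
are bijective.

Thus $\gamma_i$ has a unique fibrewise linear lifting $\tilde\gamma_i$ to $\sE'$ which is the identity over $R_i$. The endomorphism $\tilde\gamma_i^{\,7}$ is the identity over $R_i$, hence everywhere. The conjugate $\tilde\gamma_j\tilde\gamma_i\tilde\gamma_j^{-1}$ also lifts $\gamma_i$ and is the identity over $R_i$. So the liftings commute, and $c=\tilde\gamma_0\tilde\gamma_1\tilde\gamma_2$ is an automorphism of $\sE'$ with $c^7=1$. Since $\ch_2(\sE')=-12<0$, the bundle $\sE'$ is not a sum of two ample line bundles. Hence $c$ is a scalar.

On $M^{-1}\subset\sO_Y^{\oplus3}$, multiplication of the $i$-th coordinate by $\zeta$ lifts $\gamma_i$ and is the identity over $R_i$. The product of these three liftings is $\zeta$. So, after tensoring $\sE'$ with a power of $M$, the liftings define an action of $\Gamma$ in which each stabilizer acts trivially on the fibre. Such a bundle descends to $J$ \cite[Theorem 4.2.15]{HL}. Therefore $\sE'\cong f^*E'\ts B^{j}$ for a bundle $E'$ on $J$ and an integer $j$, which we may change by multiples of $7$.

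Comparing first Chern classes gives $c_1(E')\equiv\frac{5-2j}{7}\theta$. Since $\theta$ is indivisible, we may take $j=-1$. Then $E'$ is ample and $\ch(E')\equiv(2,\theta,0)$. By Proposition \ref{classify}, $E'$ is $E_3$ up to translation, sign and flat twist.

Give $B$ a metric with curvature $\frac17f^*\omega_\theta$. If $\sE'$ were Griffiths-semipositive, $f^*E'^*$ would have a smooth $\frac17f^*\omega_\theta$-negative metric. By Lemma \ref{average}, $F_3$ would then have a continuous $\frac17\omega_\theta$-negative metric. This contradicts Lemma \ref{degenerate}.
\end{proof}

\end{document}
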